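\documentclass[12pt,a4paper]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the escape to infinity in generic outer billiards\\
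  of higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
  We consider the outer billiard map $T$ around a convex body in
  $\R^{2n}$ whose boundary is smooth and positively curved. For $n=1$
  all orbits are known to be bounded. We show that for every $n\geq2$
  the opposite behavior is typical, which answers the Moser--Neumann
  question in higher dimension. More precisely, for a residual set of
  bodies in the $C^\infty$ topology there is a point $x$ such that
  $|T^kx|\to\infty$. The escape is necessarily slow: for every body
  and every orbit, $|T^kx|=O(k^\sigma)$ for all $\sigma>0$. Both
  statements are derived by viewing $T^2$ as the monodromy of a
  periodically driven system whose frequencies shrink at high energy,
  and by applying to it the anti-adiabatic transform. As an
  application, arbitrarily small smooth deformations of a ball have
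  unbounded orbits.
\end{abstract}

\section{Introduction}

The outer billiard is one of the simplest models in which one can ask
whether a conservative motion stays bounded for all times. From a
point outside a convex table one draws a tangent line, reflects the
point in the point of contact, and repeats. The question whether an
orbit can be unbounded goes back to Neumann \cite{Neu}, and Moser
\cite{Mo2} proposed it as a toy version of the stability of the solar
system. In the plane, invariant curves confine all orbits if the
boundary is sufficiently smooth and positively curved \cite{Mo1,Do}.
Unbounded orbits have been found for tables with corners, by Schwartz
for kites \cite{Sc} and by Dolgopyat and Fayad for the half-disc
\cite{DF}.

Tabachnikov \cite{Ta} extended the map to convex bodies in $\R^{2n}$,
the tangent line being chosen in the characteristic direction of the
boundary. For $n\geq2$ invariant tori do not separate the phase space,
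and the planar argument says nothing about boundedness. To our
knowledge it has remained open whether a smooth positively curved
table can have an unbounded orbit. The closest result is due to
Albers, Chavez Caliz and Tabachnikov \cite{ACT}. They showed that far
from the table the square of the map is approximated by a Hamiltonian
flow, and that an orbit, if it escapes at all, is at a distance
$O(\sqrt{k})$ after $k$ steps.

Our approach comes from the theory of driven quantum systems. Duclos,
Lev and \v{S}\v{t}ov\'\i\v{c}ek \cite{DLS}, building on Howland
\cite{Ho}, studied periodic perturbations of a Hamiltonian with
eigenvalues $E_j\sim j^\alpha$, $0<\alpha<1$. Since the spectral gaps
shrink, at high energy the driving is fast in comparison with the
internal motion. A gauge transformation generated by the time integral
of the perturbation, called the anti-adiabatic transform, then trades
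the perturbation for its time average and a remainder of lower order.
By repeating this step they obtained arbitrarily small exponents in
the bound on the energy growth; see \cite{Mon} for a later result on
sublinear dispersion. In classical mechanics the counterpart is
averaging over a fast phase \cite{Ne,BG}. The outer billiard fits this
scheme with $\alpha=1/2$: the energy is comparable to $|x|$, the
actions to $|x|^2$, and the frequencies to $1/|x|$.

Let us describe the result. Denote by $\KK$ the set of compact convex
bodies in $\R^{2n}$ with a $C^\infty$ boundary whose second
fundamental form is positive definite. Let $J$ be the standard complex
structure. For $K\in\KK$ and $x\notin K$ there is exactly one point
$c\in\partial K$ such that $c-x$ is a positive multiple of $J$ applied
to the outer normal at $c$, and one sets $Tx=2c-x$ \cite{Ta}. We claim
that if $n\geq2$ then for a generic $K\in\KK$ there is an orbit with
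\[
  |T^kx|\to\infty \quad\textrm{as }k\to+\infty,
\]
and that for all $K\in\KK$ every orbit obeys $|T^kx|=O(k^\sigma)$ for
each $\sigma>0$ (see Theorem~\ref{main}). No closeness to an
integrable table is assumed. The proof gives no lower bound on the
speed of escape, and it does not cover real-analytic tables.

Let us compare this with earlier work. The upper bound replaces the
exponent $1/2$ of \cite{ACT} by any positive number. The escape is an
instance of Arnold diffusion \cite{Ar}, and we borrow several ideas
from that subject. These are the scattering map \cite{DLlS}, the drift
for a pair of annulus maps without a common invariant curve
\cite{Moe,LC}, the shadowing of such a drift \cite{GT,GLS}, and the
removal of common invariant curves within a finite-dimensional family
of perturbations \cite{GT}. The genericity theorem of Gelfreich and
Turaev \cite{GT} does not apply here. It concerns a compact cylinder
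and general symplectic perturbations, whereas our cylinder is
unbounded, its hyperbolicity per step tends to zero, and only the
table may be changed. Clarke and Turaev \cite{CT} overcame related
difficulties for the ordinary billiard inside a convex body and found
orbits approaching the boundary. In the present paper the
anti-adiabatic transform, iterated to a high order, turns the dynamics
on every dyadic range of energies into a small perturbation of one
fixed product map.

\section{The escape to infinity and its rate}

\subsection{The billiard as a periodically driven system}

We set $\omega(x,y)=\langle Jx,y\rangle$ and $X_G=-J\nabla G$, so that
$\omega(X_G,\cdot)=\dd G$. The unit sphere is called $\Sp$, and
$\T=\R/\Z$. A body $K$ is identified with its support function $h$,
which is homogeneous of degree one. In this way $\KK$ becomes an open
subset of $C^\infty(\Sp)$, hence a second countable Baire space. In
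terms of the outer normal $v$ at the point of contact, normalized by
$Jv=c-x$, the map reads
\begin{equation}
  \label{eq:T}
  x=\nabla h(v)-Jv,\qquad Tx=\nabla h(v)+Jv.
\end{equation}
Put
\[
  G(x)=2h(Jx),\qquad \check G(x)=G(-x),\qquad H=G+\check G.
\]
The function $H$ is even, positive and homogeneous of degree one, and
the hypersurface $\{H=1\}$ is convex and positively curved.

The field $X_G$ is bounded and its derivative is $O(1/|x|)$. Hence far
from the origin one can define the midpoint map $M_G$ by
\[
  M_G\big(m-\tfrac12X_G(m)\big)=m+\tfrac12X_G(m).
\]
For $m=-Jv$ we have $X_G(m)=-2\nabla h(v)$, and (\ref{eq:T}) gives
\begin{equation}
  \label{eq:T2}
  T=-M_G,\qquad T^2=M_{\check G}\circ M_G.
\end{equation}

\begin{definition}
  A smooth function $F(t,x)$, defined for $t\in\T$ and large $|x|$,
  belongs to the class $S^a$ if
  $|\partial_t^j\partial_x^\beta F|\leq C_{j,\beta}|x|^{a-|\beta|}$
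  for all $j$ and $\beta$. The same notation is used for
  vector-valued functions.
\end{definition}

The Poisson bracket of elements of $S^a$ and $S^b$ lies in
$S^{a+b-2}$. Thus the bracket with a function of order one lowers the
order by one. This replaces the shrinking gap condition of \cite{DLS}.

\begin{lemma}
  \label{suspension}
  Far from the origin, $T^2$ is the time-one map of a Hamiltonian
  $\HH(t,x)\in S^1$ whose time average equals $H$ modulo $S^0$. For
  $t\in[0,\frac12]$ the value $\HH(t,x)$ depends only on $G$ within a
  bounded distance of $x$, and for $t\in[\frac12,1]$ only on $G$
  within a bounded distance of $-x$. If $G$ is replaced by $G+\eps g$
  then along any trajectory, at $\eps=0$ and for $k\in\Z$,
  \begin{equation}
    \label{eq:melnikov}
    \int_k^{k+1/2}\partial_\eps\HH(t,x(t))\,\dd t=g(m_k),
    \quad\textrm{where }x(k)=m_k-\tfrac12X_G(m_k).
  \end{equation}
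\end{lemma}

\begin{proof}
  For $\chi\in[0,1]$ define $G_\chi(z)=G(m)$, where
  $z=m+\frac\chi2X_G(m)$. Then $G_\chi-G\in S^0$. Fix $x$, let
  $m=m(\chi)$ solve $x=m-\frac\chi2X_G(m)$, and let
  $z(\chi)=2m-x=M_{\chi G}\,x$. With $L=\frac\chi2DX_G(m)$ and a dot
  for $\dd/\dd\chi$ one has
  \[
    \dot z=2\dot m=(1-L)^{-1}X_G(m).
  \]
  The matrix $L$ is infinitesimally symplectic. Hence for every vector
  $w$,
  \[
    \dd G_\chi(w)=\omega\big(X_G(m),(1+L)^{-1}w\big)=\omega(\dot z,w),
  \]
  and so $G_\chi$ generates the isotopy $M_{\chi G}$. If $G$ is varied
  with $z$ fixed then $\partial_\eps m=-\frac\chi2(1+L)^{-1}X_g(m)$.
  Consequently
  \[
    \partial_\eps G_\chi(z)=g(m)+\omega(X_G,\partial_\eps m)
    =g(m)+\chi\,\omega(X_g,\dot m)=\frac{\dd}{\dd\chi}\big(\chi\,g(m)\big).
  \]
  Choose a smooth function $\chi(t)$ on $[0,\frac12]$ with values in
  $[0,1]$, equal to $0$ near $0$ and to $1$ near $\frac12$. Set
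  $\HH=\chi'(t)G_{\chi(t)}$ on $[0,\frac12]$. On $[\frac12,1]$ use the
  same formula with $\check G$ and $t-\frac12$. All the claims now
  follow from (\ref{eq:T2}).
\end{proof}

\subsection{The main theorem}

\begin{theorem}
  \label{main}
  Let $T$ be the outer billiard map around $K\in\KK$.
  \begin{enumerate}
  \item[(i)] For every $\sigma>0$ there is $C=C(K,\sigma)$ such that
    \[
      |T^kx|\leq C\,(1+|x|+|k|^\sigma)
      \quad\textrm{for all }x\notin K,\ k\in\Z.
    \]
  \item[(ii)] Let $n\geq2$. There is a residual subset of $\KK$ such
    that for every $K$ in this subset some point $x\notin K$ satisfies
    $\lim_{k\to+\infty}|T^kx|=\infty$.
  \end{enumerate}
\end{theorem}

\begin{remark}
  (i) The second statement is false for $n=1$ by \cite{Mo1,Do}. For
  $n\geq2$ it cannot be extended to all bodies, as the ball shows.

  (ii) The orbit is constructed near a closed orbit of $H$ and a
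  homoclinic loop attached to it. We make no claim about the measure
  of the set of escaping points.
\end{remark}

\subsection{Applications}

\subsubsection{Deformations of the ball}

For the unit ball $h(v)=|v|$, and (\ref{eq:T}) gives $|Tx|=|x|$. A
residual set is dense, and so this stability is destroyed by suitable
perturbations of any prescribed smallness.

\begin{corollary}
  For $n\geq2$, every $C^\infty$ neighborhood of the unit ball in
  $\R^{2n}$ contains a body with an outer billiard orbit that tends to
  infinity, more slowly than any power of the number of steps.
\end{corollary}

\subsubsection{Energy drift for a symplectic integrator}

By (\ref{eq:T2}), $T^2$ is a splitting scheme for $H=G+\check G$ in
which each part is integrated by the implicit midpoint rule. Estimate
(\ref{eq:Adot}) below implies that, for any $N$, the error
$|H(T^{2k}x)-H(x)|$ is bounded uniformly in large $x$ and
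$|k|\leq|x|^N$. Bounds of this kind are familiar from backward error
analysis \cite{BG}. Theorem~\ref{main} shows that for $n\geq2$ and a
generic $G$ of our class the restriction on $k$ cannot be dropped.

\section{Derivation of the main result}

\subsection{Three additional theorems}

The first theorem is the analogue of the normal form in \cite{DLS}.

\begin{theorem}
  \label{normalform}
  For every $N\in\mathbb{N}$ there is a $1$-periodic family of
  symplectic maps $\Psi_t$, defined far from the origin, with
  $\Psi_0=\id$ and $\Psi_t-\id\in S^0$, which transforms $\HH$ into
  \[
    A(x)+B(t,x),\qquad A-H\in S^0,\quad B\in S^{-N}.
  \]
  The values of $\Psi$, $A$ and $B$ at $x$ depend only on $G$ within a
  bounded distance of $\pm x$. They depend continuously on $K$, and
  smoothly on parameters entering $K$ smoothly. Any finite set of the
  estimates holds locally uniformly in $K$.
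\end{theorem}

\begin{definition}
  A body $K\in\KK$ is \emph{chaotic at infinity} if the flow of $H$ on
  $\{H=1\}$ has a hyperbolic closed orbit with a homoclinic orbit
  along which the stable and unstable manifolds are transverse in
  $\{H=1\}$.
\end{definition}

\begin{theorem}
  \label{chaos}
  For $n\geq2$ the bodies which are chaotic at infinity form an open
  and dense subset of $\KK$.
\end{theorem}

\begin{theorem}
  \label{escape}
  Every body $K_0$ which is chaotic at infinity has an open
  neighborhood $\UU\subset\KK$ such that all bodies in a residual
  subset of $\UU$ have an orbit tending to infinity.
\end{theorem}

\subsection{Proof of Theorem~\ref{main}}

Along the trajectories of $A+B$ one has
\begin{equation}
  \label{eq:Adot}
  \Big|\frac{\dd A}{\dd t}\Big|=|\{A,B\}|\leq C|x|^{-N-1}.
\end{equation}
Since $A$ is comparable to $|x|$, the derivative of $A^{N+2}$ is
bounded as long as the trajectory stays outside a sufficiently large
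ball. At integer times $\Psi_t=\id$, and the trajectory runs through
the iterates of $T^2$. We apply this from the initial time, or from
the last visit to the ball if there is one. Using also
$\big||Tx|-|x|\big|\leq C$ we get
$|T^kx|\leq C(1+|x|+|k|^{1/(N+2)})$. This proves (i).

The open dense set of Theorem~\ref{chaos} is covered by countably many
of the neighborhoods from Theorem~\ref{escape}. The bodies without an
escaping orbit form a meager subset of each of them, and therefore a
meager subset of $\KK$. This proves (ii). \qed

\subsection{The idea of the proof of Theorem~\ref{escape}}

Without the remainder $B$, the energy $E=A(x)$ is conserved and every
high energy level carries a hyperbolic closed orbit with a homoclinic
loop. We record the state of the system each time the direction
$x/|x|$ crosses a fixed section. Together with the phase $t$ of the
driving, the closed orbits then form a cylinder with coordinates
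$(E,t)$. It carries two maps: $f$, which corresponds to one turn along
the closed orbit, and $s$, which corresponds to one excursion along
the loop.

One turn takes a time of order $E$. For this reason the return map has
large derivatives, and one cannot treat $B$ as a perturbation
directly. For $E\sim\lambda$ we pass to the $\lambda^2$-fold cover of
the circle of phases. This makes the autonomous return map close to a
fixed product map, at the price of a factor $\lambda^2$ for each phase
derivative of $B$. Theorem~\ref{normalform}, proved in
Section~\ref{sec:aa}, allows us to pay this price
(Section~\ref{sec:reduction}).

The billiard feels the table only at the points of contact. A
deformation in a very small region can therefore act on a single step
of a single excursion. With such deformations we show that generically
$f$ and $s$ have no common invariant graph (Section~\ref{sec:graphs}).
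Then an orbit can pass from $E\approx\lambda$ to $E\approx2\lambda$,
and these passages can be concatenated (Section~\ref{sec:escape}).
Theorem~\ref{chaos} is independent of all this and is proved in
Section~\ref{sec:chaos}.

\section{The anti-adiabatic transform}
\label{sec:aa}

\begin{proposition}
  \label{step}
  Let $A\in S^1$ be independent of $t$, let $Z\in S^a$ with $a\leq1$,
  and let $\bar Z$ be the time average of $Z$. There is a $1$-periodic
  symplectic change of variables, equal to the identity at $t=0$ and
  modulo $S^0$ for all $t$, which transforms $A+Z$ into $A+\bar Z+Z_1$
  with $Z_1\in S^{a-1}$.
\end{proposition}

\begin{proof}
  The function
  \[
    F(t,x)=\int_0^t\big(Z(t',x)-\bar Z(x)\big)\,\dd t'
  \]
  is periodic, lies in $S^a$ and vanishes at $t=0$. Let $\varphi_t^r$,
  $0\leq r\leq1$, be the Hamiltonian flow of $F(t,\cdot)$ with $t$
  frozen. Since $X_F\in S^{a-1}\subset S^0$, Gronwall's inequality
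  applied to the variational equations gives
  $\varphi_t^r-\id\in S^{a-1}$ uniformly in $r$. Composition with
  $\varphi_t^r$ thus preserves all the classes. Integrating the
  Poisson bracket along the flow one finds that
  \begin{equation}
    \label{eq:gain}
    W\in S^b\ \Longrightarrow\ W\circ\varphi_t^r-W\in S^{a+b-2}.
  \end{equation}
  The substitution $x\mapsto\varphi_t^1(x)$ yields the Hamiltonian
  \[
    (A+Z)\circ\varphi_t^1-\int_0^1(Z-\bar Z)\circ\varphi_t^r\,\dd r.
  \]
  By (\ref{eq:gain}) with $b=1$, it equals $A+Z-(Z-\bar Z)$ modulo
  $S^{a-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{normalform}]
  Start from $A=0$, $Z=\HH$, $a=1$, and apply Proposition~\ref{step}
  $N+1$ times, each time adding $\bar Z$ to $A$. The first average
  equals $H$ modulo $S^0$, and the later ones lie in $S^0$. Only
  finitely many integrations in $t$ and flows with bounded
  displacement are used. Together with Lemma~\ref{suspension} this
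  gives the assertions on locality, dependence on $K$ and uniformity.
\end{proof}

\section{The reduction to an annulus}
\label{sec:reduction}

\subsection{Formulation of the result}

The radial projection onto $\Sp$ turns the flow of $H$ on $\{H=1\}$
into the flow of
\[
  Y_H(u)=H(u)\big(X_H(u)-\langle X_H(u),u\rangle u\big).
\]
Let $K_0$ be chaotic at infinity, let $Y_0$ be its field, and let
$\pp,\qq\subset\Sp$ be the closed orbit and the homoclinic orbit. Pick
$u_*\in\qq$. The flow commutes with $u\mapsto-u$. If $-u_*$ belonged
to $\pp$ or to $\qq$ then $u_*$ would be periodic. Hence there is an
open cone $\CC$ around $u_*$ such that
\begin{equation}
  \label{eq:cone}
  \overline\CC\cap\pp=\emptyset,\qquad
  (-\overline\CC)\cap(\pp\cup\qq)=\emptyset.
\end{equation}

Let $\Sigma\subset\Sp$ be a small section transverse to $\pp$, and let
$P_0$ be the return map. Choose coordinates $y=(\xi,\eta)$ in which
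the local stable manifold of the fixed point $y=0$ is $\{\eta=0\}$ and
the local unstable manifold is $\{\xi=0\}$. In adapted norms, and on a
small box $|\xi|,|\eta|\leq\varrho$, the derivative of $P_0$ is nearly
block diagonal. It contracts $\xi$, and its inverse contracts $\eta$,
by a factor less than some $\nu<1$. Choose points $y^-\in\{\xi=0\}$
and $y^+\in\{\eta=0\}$ inside the box such that the arc of $\qq$ from
$y^-$ to $y^+$ contains $u_*$. Let $Q_0$ be the transition map along
this arc, defined near $y^-$. We take $\Sigma$ and the domain of $Q_0$
so small that the orbit segments defining $P_0$ stay away from
$\pm\overline\CC$, and those defining $Q_0$ stay away from
$-\overline\CC$.

For $K$ near $K_0$ apply Theorem~\ref{normalform} with $N=29$. In the
new variables consider the section
\[
  \hat\Sigma=\{(x,t):\ x/|x|\in\Sigma,\ |x|\textrm{ large}\},
\]
with coordinates $(y,E,t)$, where $E=A(x)$. Let $P$ and $Q$ be the
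maps induced on $\hat\Sigma$ by the trajectories of $A+B$ whose
directions follow $\pp$ and the arc of $\qq$, respectively. Set
\[
  \alpha=\tfrac12\omega(x,\dd x)+(A+B)\,\dd t,\qquad \Omega=\dd\alpha.
\]
A map is called \emph{exact} if it preserves the integrals of $\alpha$
over loops. By the Poincar\'e--Cartan theorem, $P$ and $Q$ are exact.

A \emph{graph} will mean a curve $E=\gamma(t)$ with $\gamma$
continuous on $\T$. An invariant graph is \emph{minimal} if the map
acting on it is conjugate to an irrational rotation. We write
\[
  \mathcal{Z}_\lambda=\{(E,t):\ \lambda/2\leq E\leq5\lambda/2\}.
\]

\begin{proposition}
  \label{reduction}
  There are a neighborhood $\UU$ of $K_0$ and $\lambda_0$ such that
  for all $K\in\UU$ and all integers $\lambda\geq\lambda_0$ one has
  the following objects: a locally $P$-invariant surface
  $\Lambda\subset\hat\Sigma$ parametrized by
  $(E,t)\in\,]\lambda/4,4\lambda[\,\times\T$, the map $f=P|_\Lambda$,
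  a second map $s$ on $\Lambda$, and a local stable manifold $W^s$
  with a submersion $\pi^s:W^s\to\Lambda$ such that
  $\pi^s\circ P=f\circ\pi^s$. They have the following properties.
  \begin{enumerate}
  \item[(a)] The maps $f$ and $s$ depend continuously on $K$. Up to
    errors $O(\lambda^{-6})$ in $C^6$,
    \[
      f(E,t)=(E,t+\Theta(E)),\qquad s(E,t)=(E,t+\Theta_1(E)).
    \]
    Here $\Theta'$ lies between two positive constants, and its
    derivatives up to order six are bounded, uniformly in $K$ and
    $\lambda$. Moreover,
    $\Omega|_\Lambda=(1+O(\lambda^{-6}))\,\dd E\wedge\dd t$ in $C^5$.
  \item[(b)] The map $f$ is exact and has a minimal graph in every
    strip $|E-E_0|\leq1$ of $\Lambda$. Let $\AAA$ be the closed
    annulus between two such graphs, with $E_0=\lambda/3$ and
    $E_0=3\lambda$. Then $s$ is an exact embedding of
    $\mathcal{Z}_\lambda$ into the interior of $\AAA$.
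  \item[(c)] For every $\delta>0$ there is $k_0$ with the following
    property. If $k\geq k_0$, $w\in W^s$, $b=\pi^sw\in\AAA$ and
    $f^kb\in\mathcal{Z}_\lambda$, then there is $w'$ within $\delta$
    of $w$ such that
    \[
      QP^kw'\in W^s,\qquad \pi^s(QP^kw')=s(f^kb).
    \]
    All the intermediate points satisfy $\lambda/4<E<4\lambda$.
  \item[(d)] A minimal graph $\gamma$ in the strip $|E-2\lambda|\leq1$
    is also a minimal graph at the scale $2\lambda$. Every point of
    $(\pi^s)^{-1}(\gamma)$ at the scale $\lambda$ has a $P$-iterate in
    $(\pi^s)^{-1}(\gamma)$ at the scale $2\lambda$.
  \item[(e)] Let $g$ be smooth away from the origin, homogeneous of
    degree one and supported in $\CC\cup\{0\}$. Replacing $G$ by
    $G+\eps g$, with $\eps$ small, does not change $\Lambda$ and $f$.
    The map $s_\eps(a)$ is $C^1$ in $(\eps,a)$, also for several
    parameters $\eps$. If $a_i=(E_i,i/3)\in\mathcal{Z}_\lambda$,
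    $i=1,2,3$, and $|E_i-E_j|\leq\lambda^{-2}$, then the linear map
    \[
      g\mapsto\big(\partial_\eps s_\eps(a_i)|_{\eps=0}\big)_{i=1,2,3}
      \in\R^6
    \]
    is onto.
  \end{enumerate}
\end{proposition}

\subsection{The construction}

For large $|x|$ the pair $u=x/|x|$, $E=A(x)$ is a system of
coordinates. With a new time $\tau$ given by $\dd t=E\,\dd\tau$, the
equations of motion read
\[
  u'=Y_H(u)+b_0+b_1,\qquad E'=b_2,\qquad t'=E.
\]
Here $b_0\in S^{-1}$ is independent of $t$ and $B$, while
$b_1,b_2\in S^{-29}$ are linear in $B$. Put
\[
  E=\lambda e,\qquad t=\lambda^2\theta,\qquad\theta\in\T.
\]
This amounts to passing to the $\lambda^2$-fold cover of the
$t$-circle. Furthermore, replace $B$ by $\kappa\lambda^8B$ with
$|\kappa|\leq1$. The true system corresponds to $\kappa=\lambda^{-8}$,
and the autonomous one to $\kappa=0$. We get
\begin{equation}
  \label{eq:scaled}
  u'=Y_H+b_0+\kappa\lambda^8b_1,\quad
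  e'=\kappa\lambda^7b_2,\quad
  \theta'=e/\lambda,\quad\kappa'=0.
\end{equation}
Let $1/6\leq e\leq6$. A derivative in $\theta$ costs a factor
$\lambda^2$, and the derivatives in $u$ and $e$ cost nothing. Since
$8+2\cdot10-29=-1$, the field (\ref{eq:scaled}) differs from
$(Y_H,0,0,0)$ by $O(1/\lambda)$ in $C^{10}$. Hence, if $\UU$ is small
and $\lambda_0$ is large, then in these variables $P$ and $Q$ are as
close as we wish in $C^{10}$ to $P_0\times\id$ and $Q_0\times\id$.

Multiply the difference $P-P_0\times\id$ by a fixed cut-off function
of $(e,\kappa)$, equal to one for $1/5\leq e\leq5$, $|\kappa|\leq1/2$
and vanishing near the ends of the ranges. The variables
$(e,\theta,\kappa)$ can then be regarded as running over a fixed torus
$\mathcal M$. We apply to the modified map the theorem on normally
hyperbolic invariant manifolds and their stable and unstable
fibrations in the following form.

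\begin{lemma}[\cite{HPS,Fe}]
  \label{nhim}
  Let $\mathcal M$ be a torus and let $P$ be sufficiently close to
  $P_0\times\id_{\mathcal M}$ in $C^{10}$. Then near
  $\{y=0\}\times\mathcal M$ there are coordinates $(\xi,\eta,a)$,
  close in $C^8$ to the product coordinates, with these properties.
  The sets $W^s=\{\eta=0\}$, $W^u=\{\xi=0\}$ and
  $\Lambda=W^s\cap W^u$ consist of the points whose forward, backward
  and full orbit, respectively, stays near $\{y=0\}\times\mathcal M$.
  On $W^s\cup W^u$ the $a$-component of $P$ equals $f(a)$, where
  $f=P|_\Lambda$. The manifolds and the projections $\pi^s$, $\pi^u$
  given by the coordinate $a$ depend continuously on $P$.
\end{lemma}

From now on $\xi,\eta$ denote these coordinates, and $W^s$, $W^u$ are
restricted to $|\xi|,|\eta|<\varrho$. On $\Lambda$ we take
$a=(e,\theta,\kappa)$. The Lipschitz constants of $f^{\pm1}$, of
$P|_{W^s}$ and of $P^{-1}|_{W^u}$ are at most some $\mu>1$ which is
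close to one. In particular we may assume that
\begin{equation}
  \label{eq:rates}
  \mu\nu<1.
\end{equation}
The manifolds and the projections are determined by the dynamics. They
therefore respect the slices $\kappa=\mathrm{const}$, commute with the
deck translation $\theta\mapsto\theta+\lambda^{-2}$, and descend to
$\hat\Sigma$.

By transversality and the implicit function theorem, for each $a$ with
$1/4<e<4$ and $|\kappa|<1/2$ there is exactly one point $z(a)$ near
$y=y^-$ such that
\[
  z(a)\in W^u,\qquad\pi^uz(a)=a,\qquad Qz(a)\in W^s.
\]
Define the scattering map by $s=\pi^s\circ Q\circ z$. The maps $f$,
$z$ and $s$ are bounded in $C^7$ uniformly in $K$ and $\lambda$, and
$s$ is close to the identity in the scaled variables.

\begin{proof}[Proof of Proposition~\ref{reduction}\,(a), (b)]
  For $\kappa=0$ the energy is conserved and all objects commute with
  all translations of $t$. Thus $f$ and $s$ have exactly the form
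  stated in (a), with $\Theta(E)$ being the period of the closed orbit
  of $A$ on the level $E$. The field $Y_H+b_0$ has a hyperbolic closed
  orbit whose $\tau$-period is a positive constant modulo $S^{-1}$,
  and $\Theta(E)$ is $E$ times this period. This gives the bounds on
  $\Theta$. Moreover, for $\kappa=0$ the point $x$ on $\Lambda$ is a
  function of $E$ alone, and so $\Omega|_\Lambda=\dd E\wedge\dd t$.

  In passing to $\kappa=\lambda^{-8}$, the maps $f$, $s$, $z$ and the
  embedding of $\Lambda$ change by $O(\lambda^{-8})$ in $C^6$ in the
  scaled variables. Returning to the variables $x$, $E$, $t$ costs at
  most a factor $\lambda^2$. This proves (a).

  The map $f$ is exact because $P$ is. It therefore has the
  intersection property, and the invariant curve theorem for
  $C^5$-small perturbations of an integrable twist map \cite{Ru,He}
  provides the minimal graphs. The annulus $\AAA$ is invariant. Hence
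  the forward orbits in $W^s$ and the backward orbits in $W^u$ which
  lie over $\AAA$ never feel the cut-off.

  Let $\ell$ be a smooth loop in $W^s$ lying over $\AAA$. The loop
  $P^k\ell$ has length $O(\mu^k)$ and its $\xi$-coordinate is
  $O(\nu^k)$. Together with $f^k\pi^s\ell$ it thus bounds a cylinder
  of area $O(\mu^k\nu^k)$. By Stokes' theorem, the exactness of $P$
  and (\ref{eq:rates}), the integrals of $\alpha$ over $\ell$ and
  $\pi^s\ell$ coincide. The same argument applies to $W^u$. Hence $s$
  is exact, and (b) is proved.
\end{proof}

The last argument also shows that, over the interior of $\AAA$,
\begin{equation}
  \label{eq:pullback}
  \Omega|_{W^s}=(\pi^s)^*\Omega,\qquad\Omega|_{W^u}=(\pi^u)^*\Omega.
\end{equation}

\subsection{Shadowing and change of scale}

\begin{proof}[Proof of Proposition~\ref{reduction}\,(c)]
  This is a uniform inclination lemma, cf.\ \cite{GT,GLS}. We work in
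  the coordinates of Lemma~\ref{nhim}, with $\kappa$ fixed. Call a
  \emph{stable disc} the graph of a $1$-Lipschitz map
  $\xi\mapsto(\eta,a)$ defined for $|\xi|\leq\varrho$, with
  $|\eta|\leq\varrho$. The derivative of $P$ is nearly block diagonal,
  and its blocks are contracting, expanding and nearly neutral. Hence
  the preimage of a stable disc contains a stable disc.

  The preimage under $Q_0$ of a small piece of $\{\eta=0\}$ around
  $y^+$ is transverse to $\{\xi=0\}$. By the inclination lemma for the
  fixed point of $P_0$, after a certain number $l$ of further
  preimages under $P_0$ it contains a graph of small slope over
  $|\xi|\leq\varrho$. The number $l$ depends only on $K_0$. By
  $C^1$-closeness, the preimage under $QP^l$ of the fiber
  $(\pi^s)^{-1}(s(f^kb))$ contains a stable disc $\Delta$ passing
  through $P^{-l}z(f^kb)$. The coordinates of this point are $\xi=0$
  and $a=f^{k'}b$, where $k'=k-l$.

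  Take $k'$ successive preimages of $\Delta$. We obtain an orbit
  $w_j=(\xi_j,\eta_j,a_j)$, $0\leq j\leq k'$, which stays in the box,
  ends on $\Delta$, and has $\xi_0=\xi(w)$. Since $W^s$ and $W^u$ are
  invariant,
  \[
    |\xi_j|\leq\varrho\nu^j,\qquad
    |\eta_j|\leq\varrho\nu^{k'-j},\qquad
    |a_{k'}-f^{k'}b|\leq\varrho\nu^{k'}.
  \]
  The $a$-component of $P$ equals $f(a)$ whenever $\xi=0$ or $\eta=0$.
  Hence $|a_{j+1}-f(a_j)|\leq C|\xi_j||\eta_j|\leq C\nu^{k'}$. Going
  backward from $j=k'$ we get
  \[
    |a_j-f^jb|\leq C(k'+1)(\mu\nu)^{k'},\qquad 0\leq j\leq k'.
  \]
  By (\ref{eq:rates}) the right-hand side tends to zero. So for large
  $k$ the orbit stays in the required range of energies, and $w'=w_0$
  is within $\delta$ of $w=(\xi_0,0,b)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{reduction}\,(d)]
  The section $\hat\Sigma$, its coordinates $(y,E,t)$ and the
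  unmodified map $P$ do not depend on $\lambda$. The curve $\gamma$ is
  a $P$-invariant set close to $y=0$. By Lemma~\ref{nhim} it lies in
  the surface $\Lambda$ of the scale $2\lambda$. If $\pi^sw=a\in\gamma$
  at the scale $\lambda$, then the distance between $P^kw$ and $P^ka$
  is $O(\nu^k)$. Hence for large $j$ the point $P^jw$ belongs to the
  manifold $W^s$ of the scale $2\lambda$. The $f$-orbit of its
  projection approaches that of $P^ja$ at the rate $O(\nu^k)$. By
  (\ref{eq:rates}) this projection equals $P^ja$.
\end{proof}

\subsection{Variation of the scattering map}

\begin{proof}[Proof of Proposition~\ref{reduction}\,(e)]
  By (\ref{eq:cone}) and the locality in Theorem~\ref{normalform}, the
  perturbation changes neither $\Psi$, $A$, $B$ near $\hat\Sigma$ nor
  the trajectories defining $P$. So all the objects of
  Lemma~\ref{nhim} are unchanged, and only $Q=Q_\eps$ varies. The
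  implicit function theorem gives the differentiability of $z_\eps$
  and $s_\eps$.

  We first compute the derivative at $\eps=0$. Since $\Psi$ does not
  depend on $\eps$ near the section, we may work in the original
  variables, with the form
  $\alpha_\eps=\frac12\omega(x,\dd x)+\HH_\eps\,\dd t$. On the section
  this form is independent of $\eps$. Let $\mathcal S_\eps(w)$ be its
  integral along the trajectory from $w$ to $Q_\eps w$. The principle
  of stationary action gives
  \[
    Q_\eps^*\alpha_0-\alpha_0=\dd\mathcal S_\eps,\qquad
    \partial_\eps\mathcal S=W+\alpha_0(\partial_\eps Q),\qquad
    W=\int\partial_\eps\HH\,\dd t.
  \]
  Differentiating the first equality and using Cartan's formula we get
  $\Omega(\partial_\eps Q,\dd Q\,\cdot)=\dd W$. The trajectory stays
  away from $-\overline\CC$. Hence, by Lemma~\ref{suspension},
  \[
    W=\sum_k g(m_k),
  \]
  the sum being taken over the integer times $k$ during the
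  transition. Now let $v$ be tangent to $\Lambda$ at $a$. By
  (\ref{eq:pullback}) for $W^s$,
  \begin{align*}
    \Omega(\partial_\eps s,\dd s\,v)
    &=\Omega\big(\partial_\eps Q+\dd Q\,\partial_\eps z,\ \dd Q\,\dd z\,v\big)\\
    &=\dd W(\dd z\,v)+\Omega(\partial_\eps z,\dd z\,v).
  \end{align*}
  The last term vanishes by (\ref{eq:pullback}) for $W^u$, because
  $\pi^uz_\eps(a)=a$. Thus
  \begin{equation}
    \label{eq:variation}
    \Omega(\partial_\eps s,\dd s\,\cdot)=\dd(W\circ z).
  \end{equation}
  It remains to show that the three covectors $\dd(W\circ z)(a_i)$ can
  be prescribed arbitrarily.

  Let $x^i(t)$ be the transition trajectory starting from $z(a_i)$, in
  the variables of Theorem~\ref{normalform}, and let $m^i_k$ be its
  midpoints. We claim that the rays through the points $m_k^i$ are
  pairwise distinct. Let $x^*(t)$ be the trajectory of the autonomous
  system $\kappa=0$ starting from its own point $z(E_1,0)$. The
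  autonomous trajectory associated with $(E_1,i/3)$ is $x^*(t-i/3)$.
  In the scaled variables, its initial point differs from $z(a_i)$ by
  $O(\lambda^{-3})$, and the vector fields differ by
  $O(\lambda^{-8})$. The transition takes a bounded $\tau$-time. So
  the two solutions of (\ref{eq:scaled}) stay within
  $O(\lambda^{-3})$, that is, within $O(\lambda^{-2})$ in $x$ and
  $O(\lambda^{-1})$ in $t$. Since $\dd x/\dd t$ is bounded,
  \[
    x^i(t)=x^*(t-i/3)+O(\lambda^{-1}).
  \]
  Let $m(x)$ solve $x=m-\frac12X_G(m)$. Then $m(x)=x+O(1)$ and
  $Dm=1+O(1/\lambda)$. Put $\zeta(t)=m(x^*(t))$. As $\Psi_k=\id$ for
  $k\in\Z$, we have
  \[
    m_k^i=\zeta(k-i/3)+O(\lambda^{-1}).
  \]
  As a function of $\tau=t/E_1$, the direction $\zeta/|\zeta|$ is
  $C^1$-close to a compact arc of $\qq$, which is embedded. Hence the
  directions of $\zeta(t)$ and $\zeta(t')$ differ by at least
  $c|t-t'|/\lambda$, with $c>0$ independent of $\lambda$. The numbers
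  $k-i/3$ are at mutual distances at least $1/3$, while the errors
  change the directions only by $O(\lambda^{-2})$. This proves the
  claim.

  The direction $\zeta/|\zeta|$ passes close to $u_*$, in steps of
  size $O(1/\lambda)$. So for each $i$ there is $k$ with
  $m_k^i\in\CC$. Take $g(x)=|x|\phi(x/|x|)$, with $\phi$ supported so
  close to the direction of $m_k^i$ that $g$ vanishes near all the
  other midpoints. The covector $\dd g(m_k^i)$ can be chosen freely:
  the value of $\phi$ determines its radial part, and the differential
  of $\phi$ determines the rest. For this $g$ the function $W\circ z$
  vanishes near $a_j$ for $j\neq i$. Near $a_i$ it equals
  $g(m_k(z(a)))$. The map $a\mapsto m_k(z(a))$ is an immersion, since
  $z$ is an immersion and $\hat\Sigma$ is transverse to the flow.
  Hence $\dd(W\circ z)(a_i)$ is arbitrary, and (\ref{eq:variation})
  completes the proof.
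\end{proof}

\section{The removal of common invariant graphs}
\label{sec:graphs}

\subsection{Auxiliary facts}

By Proposition~\ref{reduction}, a change of the coordinate $E$ along
the vertical lines $t=\mathrm{const}$ makes $\Omega|_\Lambda$ the
standard area form. In the new coordinates $f$ is a small exact
perturbation of an integrable twist map. By cutting off its generating
function we extend $f|_\AAA$ to an exact area-preserving twist map of
the whole cylinder, integrable near the ends. For such maps we use the
following classical results.

\begin{lemma}
  \label{twist}
  \begin{enumerate}
  \item[(i)] \emph{(Birkhoff; see \cite[Chapter~I]{He}.)} Invariant
    graphs are Lipschitz, with a constant depending only on the twist
    and on the bound on the derivative. If an invariant open set is
    homeomorphic to the cylinder, contains the upper end and is
    bounded from below, then its boundary is an invariant graph.
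  \item[(ii)] \emph{(Aubry--Mather theory \cite{Ba,MF}.)} The union of
    all invariant graphs with a given rotation number meets each
    vertical line in at most two points.
  \end{enumerate}
\end{lemma}

In (ii) one uses that orbits on invariant graphs minimize the action,
and that the minimizing configurations with a given rotation number
form one totally ordered set in the irrational case and a union of two
such sets in the rational case.

We also need that invariant graphs are nearly horizontal. Let $(E,t)$
lie on an $f$-invariant graph in $\mathcal{Z}_\lambda$ with rotation
number $\rho$, and let $t_k$ be the lifted phase of its $k$th iterate.
Then $|t_k-t-k\rho|<1$, while (a) gives
$t_k-t=k\Theta(E)+O(k^2\lambda^{-6})$. Taking $k=\lambda^3$ we get
$\Theta(E)=\rho+O(\lambda^{-3})$. Hence, for large $\lambda_0$, every
$f$-invariant graph $\gamma\subset\mathcal{Z}_\lambda$ satisfies
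\begin{equation}
  \label{eq:osc}
  \max\gamma-\min\gamma\leq\lambda^{-2}.
\end{equation}

\subsection{Genericity}

\begin{proposition}
  \label{generic}
  For each integer $\lambda\geq\lambda_0$, let $\UU_\lambda$ be the
  set of bodies $K\in\UU$ for which no graph in $\mathcal{Z}_\lambda$
  is invariant under both $f$ and $s$. Then $\UU_\lambda$ is open and
  dense in $\UU$.
\end{proposition}

\begin{proof}
  The maps $f$ and $s$ depend continuously on $K$, and the
  $f$-invariant graphs have a common Lipschitz constant $L$. By the
  Arzel\`a--Ascoli theorem the complement of $\UU_\lambda$ is closed.

  To prove the density, fix $K\in\UU$. The constants below may depend
  on $K$ and $\lambda$. Let $\GG$ be the compact set of all
  $f$-invariant graphs in $\mathcal{Z}_\lambda$. The maximum and the
  minimum of two invariant graphs are invariant. Hence among the
  elements of $\GG$ with a rotation number $\rho$ there are a lowest
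  one, $\gamma_\rho^-$, and a highest one, $\gamma_\rho^+$. By
  Lemma~\ref{twist}\,(ii), any $\gamma\in\GG$ with rotation number
  $\rho$ is contained in $\gamma_\rho^-\cup\gamma_\rho^+$. Graphs with
  different rotation numbers are disjoint, and the twist implies that
  $\gamma_\rho^+<\gamma_{\rho'}^-$ for $\rho<\rho'$.

  For $\gamma\in\GG$ let $a_i(\gamma)=(\gamma(i/3),i/3)$, $i=1,2,3$.
  By (\ref{eq:osc}), Proposition~\ref{reduction}\,(e) applies to this
  triple. Surjectivity is an open condition and $\GG$ is compact. So
  there is one family $G+\sum_{j=1}^d\eps_jg_j$ for which the
  derivative of $\eps\mapsto(s_\eps(a_i(\gamma)))_i$ at $0$ is onto
  for all $\gamma\in\GG$, with a uniformly bounded right inverse. The
  set $\GG$ does not depend on $\eps$. Consequently there are
  uniformly bounded vectors $v_1(\gamma),v_2(\gamma),v_3(\gamma)$ in
  $\R^d$ and a ball $\mathcal B\subset\R^d$ around $0$ such that, in
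  the coordinates $(E,t)$,
  \begin{equation}
    \label{eq:transv}
    \big|\partial_{v_j(\gamma)}s_\eps(a_i(\gamma))-(\delta_{ij},0)\big|
    \leq\frac1{20(1+L)}\quad\textrm{for all }\eps\in\mathcal B,\ \gamma\in\GG.
  \end{equation}
  Call a pair $(\eps,\gamma)\in\mathcal B\times\GG$ \emph{bad} if
  $s_\eps(\gamma)=\gamma$. It suffices to show that the parameters
  $\eps$ occurring in bad pairs form a null set.

  Let $\delta>0$ be small. We sort the bad pairs according to the
  following data, where $\rho$ is the rotation number of $\gamma$:
  the interval $[l\delta^2,(l+1)\delta^2[$, $l\in\Z$, that contains
  $\int(\gamma_\rho^-+\gamma_\rho^+)\,\dd t$, and a choice of six
  signs $\iota_i,\iota_i'$ such that
  \[
    a_i(\gamma)\in\gamma_\rho^{\iota_i},\qquad
    s_\eps(a_i(\gamma))\in\gamma_\rho^{\iota_i'}.
  \]
  There are $O(\delta^{-2})$ classes. A nonnegative $2L$-Lipschitz
  function on $\T$ with integral at most $\delta^2$ is $O(\delta)$.
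  Since $\gamma_\rho^\pm$ are monotone in $\rho$, within one class
  each of these two graphs varies by $O(\delta)$ in the supremum norm.

  In a nonempty class fix one graph $\gamma_*$, with rotation number
  $\rho_*$. Write $s_\eps(a_i(\gamma_*))=(E_i(\eps),t_i(\eps))$ and
  set
  \[
    \Phi_i(\eps)=E_i(\eps)-\gamma_{\rho_*}^{\iota_i'}(t_i(\eps)),
    \qquad i=1,2,3.
  \]
  For every pair $(\eps,\gamma)$ of the class we have
  $a_i(\gamma)=a_i(\gamma_*)+O(\delta)$, and therefore
  $\Phi_i(\eps)=O(\delta)$. On the other hand, if $\eps$ and
  $\eps'=\eps+\sum_jc_jv_j(\gamma_*)$ lie in $\mathcal B$, then
  (\ref{eq:transv}) implies
  \[
    \max_i|\Phi_i(\eps')-\Phi_i(\eps)|\geq\tfrac12\max_j|c_j|.
  \]
  So the parameters of the class meet each affine space parallel to
  $v_1,v_2,v_3$ in a set of diameter $O(\delta)$. By Fubini's theorem
  they lie in a set of measure $O(\delta^3)$. Summing over the classes
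  gives $O(\delta)$, and $\delta$ was arbitrary.
\end{proof}

\section{Proof of Theorem~\ref{escape}}
\label{sec:escape}

We first carry out one doubling of the energy. For the concatenation
it is essential to land exactly on the stable set of a minimal graph,
and not merely close to it.

\begin{lemma}
  \label{doubling}
  Let $K\in\UU_\lambda$, and let $\gamma$ and $\gamma'$ be minimal
  graphs in the strips $|E-\lambda|\leq1$ and $|E-2\lambda|\leq1$. If
  an open set $U\subset\hat\Sigma$ meets $(\pi^s)^{-1}(\gamma)$, then
  some point of $U$ is carried into $(\pi^s)^{-1}(\gamma')$ by a
  finite composition of the maps $P$ and $Q$, all the intermediate
  points satisfying $\lambda/4<E<4\lambda$.
\end{lemma}

\begin{proof}
  Let $\OO$ be the open set of all points reached from $U$ by such
  compositions, including the empty one, and put
  \[
    D=\pi^s(\OO\cap W^s)\cap\operatorname{int}\AAA.
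  \]
  The set $D$ is open, $f(D)\subset D$, and $D$ meets $\gamma$. Every
  point of $\gamma$ has a backward iterate in $D$ by minimality, and
  so $\gamma\subset D$. Let $\Gamma\subset D$ be a compact set lying
  in the closed annulus between $\gamma$ and $\gamma'$. There is
  $\delta>0$ such that each $b\in\Gamma$ is the projection of a point
  of $W^s$ whose $\delta$-neighborhood lies in $\OO$. Hence
  Proposition~\ref{reduction}\,(c) gives
  \begin{equation}
    \label{eq:sf}
    s(f^k\Gamma)\subset D\quad\textrm{for all large }k.
  \end{equation}

  Let $D_0$ be the component of $D$ containing $\gamma$. Assume that
  $D_0$ does not meet $\gamma'$. Let $D_1$ be the union of $D_0$ with
  the part of the cylinder below $\gamma$. This set is open, connected
  and lies below $\gamma'$, and $f(D_1)\subset D_1$. Since $f$
  preserves the area and $\gamma$ is invariant, $D_1\setminus f(D_1)$
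  is a null set. It follows that $\overline{D_1}$ is invariant.

  Let $V$ be the component of the complement of $\overline{D_1}$ which
  contains the upper end. It is invariant, and it is homeomorphic to
  the cylinder because $\overline{D_1}$ is connected. By
  Lemma~\ref{twist}\,(i), $\beta=\partial V$ is an $f$-invariant
  graph, and $V$ is the region above it. The graph $\beta$ lies
  strictly above $\gamma$ and weakly below $\gamma'$, and it is
  contained in $\overline{D_0}$.

  Since $K\in\UU_\lambda$, we have $s(\beta)\neq\beta$. By exactness
  the signed area between $\beta$ and $s(\beta)$ is zero, and so
  $s(\beta)$ meets $V$. Hence there is a nonempty open set of points
  $b\in D_0$, lying above $\gamma$, with $s(b)\in V$. By Poincar\'e's
  theorem we can choose such a point $b$ to be recurrent under $f$.
  Let $\Gamma$ be the union of $\gamma$ with a path in $D_0$ that
  joins $\gamma$ to $b$ and does not go below $\gamma$. Take $k$ so
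  large that (\ref{eq:sf}) holds, and such that $s(f^kb)\in V$.

  The connected set $s(f^k\Gamma)\subset D$ contains $s(\gamma)$,
  which meets $\gamma$ by exactness. So it is contained in $D_0$. But
  it also contains the point $s(f^kb)\in V$, and $V\cap D_0=\emptyset$.
  This contradiction shows that $D$ meets $\gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{escape}]
  Let $\lambda_j=2^j\lambda_0$, with $\lambda_0$ an integer. By
  Proposition~\ref{generic} the set $\bigcap_j\UU_{\lambda_j}$ is
  residual in $\UU$. Let $K$ belong to it. By
  Proposition~\ref{reduction}\,(b) and (d), there are graphs
  $\gamma_j$ in the strips $|E-\lambda_j|\leq1$ such that $\gamma_j$
  and $\gamma_{j+1}$ are both minimal at the scale $\lambda_j$.

  Let $U_0\subset\hat\Sigma$ be a small open set meeting $\gamma_0$.
  Suppose that we have an open set $U_j$ which meets
  $(\pi^s)^{-1}(\gamma_j)$ at the scale $\lambda_j$.
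  Lemma~\ref{doubling} and Proposition~\ref{reduction}\,(d) provide a
  point $w_j\in U_j$ and a nonempty composition $R_j$ of the maps $P$
  and $Q$ such that $R_jw_j\in(\pi^s)^{-1}(\gamma_{j+1})$ at the scale
  $\lambda_{j+1}$. Choose a compact ball $\mathcal B_j\subset U_j$
  around $w_j$ on which $R_j$ is defined and all the intermediate
  points satisfy $E>\lambda_j/4$. Let $U_{j+1}$ be the image under
  $R_j$ of the interior of $\mathcal B_j$.

  The compact sets $(R_{j-1}\cdots R_0)^{-1}\mathcal B_j$ are nonempty
  and nested, so they have a common point. Along its trajectory the
  values of $E$ at the successive crossings of $\hat\Sigma$ tend to
  infinity. By (\ref{eq:Adot}), $E$ changes by $o(1)$ between these
  crossings. Hence $|x(t)|\to\infty$ as $t\to+\infty$. At integer
  times $x(t)$ runs through an orbit of $T^2$, and
  $\big||Tx|-|x|\big|$ is bounded. The theorem follows.
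\end{proof}

\section{Proof of Theorem~\ref{chaos}}
\label{sec:chaos}

Transverse homoclinic orbits persist under small perturbations, and so
only the density has to be proved. For $n=2$ it can also be deduced
from \cite{CDHR}. The general strategy of producing a horseshoe near
an elliptic orbit is known, see \cite{Co}. We give a direct argument
which starts from the following result.

\begin{lemma}[\cite{DDE}]
  \label{elliptic}
  A smooth compact convex hypersurface in $\R^{2n}$ which is
  positively curved and symmetric about the origin carries a closed
  characteristic all of whose Floquet multipliers lie on the unit
  circle.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{chaos}]
  Any small even change $H\to\tilde H$ is realized by the change
  $G\to G+\frac12(\tilde H-H)$ of the body. We may therefore perturb
  the hypersurface $\{H=1\}$ freely among the symmetric ones, and work
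  in its quotient by $x\mapsto-x$. A transverse homoclinic orbit in
  the quotient lifts either to a transverse homoclinic orbit or to a
  transverse heteroclinic cycle. By the inclination lemma, such a
  cycle also produces a transverse homoclinic orbit.

  Let $F$ be the return map, in the quotient, of the orbit from
  Lemma~\ref{elliptic}. It is a symplectic map near the fixed point
  $0\in\R^{2d}$, where $d=n-1\geq1$. In a symplectic flow box the
  hypersurface is the zero set of the coordinate conjugate to time.
  Replacing it by the graph of a small function with compact support
  composes $F$ with the time-dependent Hamiltonian flow of that
  function. So we are free to compose $F$ with small compactly
  supported Hamiltonian maps. It suffices to do this with
  perturbations that are small in $C^r$, for an arbitrary given $r$.

  \emph{Step 1.} Write the Jordan decomposition $DF(0)=Se^X$, where
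  $S$ is semisimple with spectrum on the unit circle and $X$ is
  nilpotent and commutes with $S$. The centralizer of $S$ in the
  symplectic group is reductive. If $X\neq0$, the Jacobson--Morozov
  theorem includes $X$ in an $\mathfrak{sl}_2$-triple commuting with
  $S$. Let $Y$ be the opposite nilpotent element of the triple. For
  $\delta>0$ the element $X-\delta Y$ generates a relatively compact
  group. Hence $Se^{X-\delta Y}$ lies in a compact subgroup, and so it
  is symplectically conjugate to a product of plane rotations. After a
  small perturbation we may thus assume that $DF(0)$ is such a
  product, with angles rationally independent together with $2\pi$.

  \emph{Step 2.} Bring $F$ to the Birkhoff normal form of an order
  much higher than $r$, and cut off the generating function of the
  remainder in a very small ball. After this $C^r$-small perturbation,
  $F$ is near $0$ the time-one map of a polynomial $p(I)$ in the
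  actions $I_1,\dots,I_d$. Let $\vartheta\in(\R/2\pi\Z)^d$ be the
  conjugate angles. Fix a small $I^0$ with positive entries. Adding to
  $p$ a small quadratic polynomial, cut off away from $0$ and $I^0$,
  we achieve that
  \[
    \omega^0=\nabla p(I^0)\in2\pi\Q^d,\qquad
    C=p''(I^0)\textrm{ is rational and invertible}.
  \]
  Diagonalizing the form $C$ over $\Q$ and clearing the denominators,
  we find linearly independent vectors $k_1,\dots,k_d\in\Z^d$ such
  that
  \[
    \langle k_i,Ck_j\rangle=0\ \ (i\neq j),\qquad
    c_i:=\langle k_i,Ck_i\rangle\neq0,\qquad
    k_i\cdot\omega^0\in2\pi\Z.
  \]

  \emph{Step 3.} Replace $F$ by the time-one map of
  $p(I)+\delta^2\sum_i\cos(k_i\cdot\vartheta)$, the second term being
  cut off by a function of $I$ equal to one near $I^0$. The rotation
  by $\omega^0$ has finite order and commutes with this flow. Hence,
  near $I=I^0$, a power of $F$ is a time shift along the flow of
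  \[
    p_\delta=p(I)-\omega^0\cdot I+\delta^2\sum_i\cos(k_i\cdot\vartheta).
  \]
  Put $I=I^0+\delta\tilde I$ and rescale the time by $\delta$. As
  $\delta\to0$, the equations of motion converge smoothly to those of
  the uncoupled pendula
  \[
    \ddot\phi_i=c_i\sin\phi_i,\qquad\phi_i=k_i\cdot\vartheta.
  \]
  Let $\vartheta^0\in\R^d$ be given by $\phi_i=0$ if $c_i>0$ and
  $\phi_i=\pi$ if $c_i<0$. For small $\delta$ the point
  $(\vartheta^0,I^0)$ is a hyperbolic equilibrium of $p_\delta$.
  Define $v$ by $k_i\cdot v=2\pi$ for all $i$, and let
  $\vartheta^*=\vartheta^0+v/2$. The translation by $v$ is a symmetry
  of $p_\delta$. The involution
  $(\vartheta,I)\mapsto(2\vartheta^*-\vartheta,I)$ preserves
  $p_\delta$ and reverses the flow.

  For the pendula, the unstable manifold of the equilibrium contains a
  product of separatrices, which is a graph over $\vartheta$ near
  $\vartheta^*$. It therefore crosses the plane
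  $\{\vartheta=\vartheta^*\}$ transversally, and this persists for
  small $\delta$. The plane is fixed pointwise by the involution. So
  the orbit through the point of intersection connects
  $(\vartheta^0,I^0)$ with $(\vartheta^0+v,I^0)$. Since
  $v\in2\pi\Q^d$, finitely many translates of this connection form a
  cycle. Thus $F$ has a cycle of hyperbolic periodic points joined by
  heteroclinic or homoclinic orbits.

  \emph{Step 4.} On each of the finitely many connecting $F$-orbits
  choose one point. Compose $F$ with a small Hamiltonian map which is
  supported near this point, fixes it, and is linear close to it. The
  tangent spaces of the stable and unstable manifolds are Lagrangian,
  and a generic small linear symplectic map makes two Lagrangian
  subspaces transverse. In this way all the connections become
  transverse. The inclination lemma then yields a transverse
  homoclinic orbit, and the proof is complete.
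\end{proof}

\begin{thebibliography}{99}

\bibitem{ACT} Albers P., Chavez Caliz A., Tabachnikov S., \emph{Outer
    symplectic billiard map at infinity}, preprint (2025).

\bibitem{Ar} Arnold V.~I., \emph{Instability of dynamical systems with
    several degrees of freedom}, Soviet Math. Dokl. \textbf{5} (1964)
  581-585.

\bibitem{Ba} Bangert V., \emph{Mather sets for twist maps and
    geodesics on tori}, Dynamics Reported \textbf{1} (1988) 1-56.

\bibitem{BG} Benettin G., Giorgilli A., \emph{On the Hamiltonian
    interpolation of near-to-the-identity symplectic mappings with
    application to symplectic integration algorithms}, J.~Stat. Phys.
  \textbf{74} (1994) 1117-1143.

\bibitem{CT} Clarke A., Turaev D., \emph{Arnold diffusion in
    multidimensional convex billiards}, Duke Math.~J. \textbf{172}
  (2023) 1813-1878.

\bibitem{CDHR} Colin V., Dehornoy P., Hryniewicz U., Rechtman A.,
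  \emph{Generic properties of 3-dimensional Reeb flows: Birkhoff
    sections and entropy}, Comment. Math. Helv. \textbf{99} (2024)
  557-611.

\bibitem{Co} Contreras G., \emph{Geodesic flows with positive
    topological entropy, twist maps and hyperbolicity}, Ann. of Math.
  \textbf{172} (2010) 761-808.

\bibitem{DDE} Dell'Antonio G., D'Onofrio B., Ekeland I., \emph{Les
    syst\`emes hamiltoniens convexes et pairs ne sont pas ergodiques
    en g\'en\'eral}, C.~R. Acad. Sci. Paris S\'er.~I \textbf{315}
  (1992) 1413-1415.

\bibitem{DLlS} Delshams A., de la Llave R., Seara T.~M.,
  \emph{Geometric properties of the scattering map of a normally
    hyperbolic invariant manifold}, Adv. Math. \textbf{217} (2008)
  1096-1153.

\bibitem{DF} Dolgopyat D., Fayad B., \emph{Unbounded orbits for
    semicircular outer billiard}, Ann. Henri Poincar\'e \textbf{10}
  (2009) 357-375.

\bibitem{Do} Douady R., \emph{Applications du th\'eor\`eme des tores
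    invariants}, Th\`ese de 3\`eme cycle, Universit\'e Paris~7 (1982).

\bibitem{DLS} Duclos P., Lev O., \v{S}\v{t}ov\'\i\v{c}ek P., \emph{On
    the energy growth of some periodically driven quantum systems with
    shrinking gaps in the spectrum}, J.~Stat. Phys. \textbf{130}
  (2008) 169-193.

\bibitem{Fe} Fenichel N., \emph{Asymptotic stability with rate
    conditions, II}, Indiana Univ. Math.~J. \textbf{26} (1977) 81-93.

\bibitem{GT} Gelfreich V., Turaev D., \emph{Arnold diffusion in a
    priori chaotic symplectic maps}, Commun. Math. Phys. \textbf{353}
  (2017) 507-547.

\bibitem{GLS} Gidea M., de la Llave R., Seara T.~M., \emph{A general
    mechanism of diffusion in Hamiltonian systems: qualitative
    results}, Comm. Pure Appl. Math. \textbf{73} (2020) 150-209.

\bibitem{He} Herman M.~R., \emph{Sur les courbes invariantes par les
    diff\'eomorphismes de l'anneau, Vol.~1}, with an appendix by
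  A.~Fathi, Ast\'erisque \textbf{103-104} (1983).

\bibitem{HPS} Hirsch M.~W., Pugh C.~C., Shub M., \emph{Invariant
    Manifolds}, Lecture Notes in Math. \textbf{583} (Springer, Berlin,
  1977).

\bibitem{Ho} Howland J.~S., \emph{Floquet operators with singular
    spectrum, III}, Ann. Inst. H.~Poincar\'e \textbf{69} (1998)
  265-273.

\bibitem{LC} Le Calvez P., \emph{Drift orbits for families of twist
    maps of the annulus}, Ergodic Theory Dynam. Systems \textbf{27}
  (2007) 869-879.

\bibitem{MF} Mather J.~N., Forni G., \emph{Action minimizing orbits in
    Hamiltonian systems}, Lecture Notes in Math. \textbf{1589}
  (Springer, Berlin, 1994) pp. 92-186.

\bibitem{Moe} Moeckel R., \emph{Generic drift on Cantor sets of
    annuli}, Contemp. Math. \textbf{292} (2002) 163-171.

\bibitem{Mon} Montalto R., \emph{Growth of Sobolev norms for time
    dependent periodic Schr\"odinger equations with sublinear
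    dispersion}, arXiv:1802.04138.

\bibitem{Mo1} Moser J., \emph{Stable and Random Motions in Dynamical
    Systems} (Princeton University Press, Princeton, 1973).

\bibitem{Mo2} Moser J., \emph{Is the solar system stable?}, Math.
  Intelligencer \textbf{1} (1978) 65-71.

\bibitem{Ne} Neishtadt A.~I., \emph{The separation of motions in
    systems with rapidly rotating phase}, J.~Appl. Math. Mech.
  \textbf{48} (1984) 133-139.

\bibitem{Neu} Neumann B.~H., \emph{Sharing ham and eggs}, Iota,
  Manchester University (1959) 14-18.

\bibitem{Ru} R\"ussmann H., \emph{Kleine Nenner I: \"Uber invariante
    Kurven differenzierbarer Abbildungen eines Kreisringes}, Nachr.
  Akad. Wiss. G\"ottingen Math.-Phys. Kl.~II (1970) 67-105.

\bibitem{Sc} Schwartz R.~E., \emph{Unbounded orbits for outer
    billiards~I}, J.~Mod. Dyn. \textbf{1} (2007) 371-424.

\bibitem{Ta} Tabachnikov S., \emph{On the dual billiard problem}, Adv.
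  Math. \textbf{115} (1995) 221-249.

\end{thebibliography}
\end{document}
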